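\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Vc}{\mathcal V}
\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[The invariant mass conjecture for Cauchy surfaces]{The invariant mass conjecture for\\ asymptotically flat Cauchy surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

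\begin{abstract}
The ADM-mass of an isolated gravitating system is computed on an asymptotically flat time-slice. The invariant mass conjecture asserts that different slices give the same value. Chru\'sciel proved this in 1988 under asymptotic assumptions on the spacetime metric around the slices. We prove the conjecture for Cauchy surfaces without such assumptions: in a globally hyperbolic spacetime satisfying the dominant energy condition, any two complete asymptotically flat Cauchy surfaces have the same ADM-mass. The decay rate is arbitrary above the threshold $\frac12$, no matter model is specified, and the relative boost of the slices need not be known to be finite. The proof joins the two surfaces by a graphical time-slice, the device with which Cederbaum and Nerz made the center of mass diverge. An explicit example shows that the weak and strong energy conditions together cannot replace the dominant one.
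\end{abstract}
\maketitle

\section{Introduction and general considerations}\label{intro}

A star or a group of black holes that is left to itself should have a total mass, and all families of observers who survey the entire system should agree on its value. We will show that this holds under very weak assumptions and that it depends on which energy condition the matter obeys.

We begin with a rough description and give precise definitions in Section \ref{notation}. A spacetime is a smooth, time-oriented, four-dimensional Lorentzian manifold $(\mathfrak M,\mathfrak g)$. Its energy-momentum tensor $\mathfrak T$ is defined by Einstein's equation $\mathfrak{Ric}-\frac12\mathfrak R\,\mathfrak g=8\pi\mathfrak T$. The \emph{dominant energy condition} (DEC) requires $\mathfrak T(X,Y)\ge0$ for all future causal vectors $X,Y$.

A \emph{time-slice} is a smooth spacelike hypersurface $M$. Its metric $g$, scalar curvature $R$, and second fundamental form $K$ determine the energy and momentum densities by
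\begin{equation}\label{constraints}
16\pi\rho=R-|K|^2+(\tr K)^2,\qquad 8\pi J=\dv(K-\tr K\,g).
\end{equation}
If the spacetime satisfies the DEC, then $\rho\ge|J|$ on every time-slice. We use the name DEC for this inequality, too.

\subsection{The mass of a time-slice}
Arnowitt, Deser, and Misner \cite{ADM} assigned an energy-momentum vector $\p=(E,\vec P)$ to each asymptotically flat end of a time-slice. Its Minkowski length $|\p|=(E^2-|\vec P|^2)^{1/2}$ is the \emph{ADM-mass}. Bartnik \cite{Bartnik} and Chru\'sciel \cite{Chr86} showed that it is independent of the asymptotic chart on the slice if the metric decays at an order $\tau>\frac12$. The mass is thus an invariant of the slice.

\subsection{The mass of a spacetime}
Whether it is an invariant of the spacetime is a separate question. The \emph{invariant mass conjecture} \cite{Chr88} states that asymptotically flat slices in the same end of a spacetime have the same mass.

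Suppose that $\mathfrak g$ approaches the Minkowski metric in a \emph{boost-type domain}, roughly $|t|\le\theta r$ with $\theta<1$. Then Stokes' theorem allows one to compare slices inside that domain \cite{Chr86}. For vacuum data, such domains are provided by Christodoulou and \'O Murchadha \cite{CO}. Chru\'sciel \cite{Chr88} proved the conjecture for asymptotically empty solutions in two cases: when the end is defined by a collection of boost-type domains, and when the metric satisfies a no-radiation condition. As far as we know, the general case has remained open, even for Cauchy surfaces.

There are two obstacles. First, one slice might leave every boost-type domain of the other. Second, without evolution equations for the matter, the data on a slice give no pointwise control of $\mathfrak g$ away from it. Exterior stability theorems such as \cite{KN} supply this control for vacuum data with additional regularity, but there is no counterpart for general matter.

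\subsection{Spacetimes with invariant mass}
Our result requires no control of $\mathfrak g$ off the two slices.

\begin{theorem}\label{main}
Let $(\mathfrak M,\mathfrak g)$ be a globally hyperbolic spacetime satisfying the DEC. Let $\Sigma_1,\Sigma_2$ be smooth spacelike Cauchy surfaces that are asymptotically flat in the same end, with ADM energy-momenta $\p_1,\p_2$. If $\p_1$ is future timelike, then so is $\p_2$, and $|\p_1|=|\p_2|$.
\end{theorem}

For complete slices with finitely many ends, all asymptotically flat, the positive mass theorem \cite{Witten,BC} gives $E\ge|\vec P|$ in each end. So either both masses vanish or Theorem \ref{main} applies.

\begin{corollary}
All complete asymptotically flat Cauchy surfaces of a spacetime satisfying the DEC have the same ADM-mass in each end.
\end{corollary}

This settles the conjecture for Cauchy surfaces. We make no claim about other hypersurfaces, nor about the form of the coordinate change between the two asymptotic charts.

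\subsection{Graphical time-slices}
Our starting point is an idea of Cederbaum and Nerz \cite{CN}, see also \cite{CHWY}. Every spacelike graph $t=T(\vec x)$ in a given spacetime solves the constraint equations and inherits the DEC, and $T$ can be prescribed independently at widely separated radii. They used a graph in the Schwarzschild spacetime oscillating like $\sin(\ln r)$ to produce a divergent center of mass.

We use the same freedom to construct a slice that follows $\Sigma_1$ up to a large radius and $\Sigma_2$ near infinity. The mass of $\Sigma_1$ is then contained in a system of total mass $|\p_2|$, which suggests $|\p_1|\le|\p_2|$. In general such a conclusion is false, because mass can hide behind a narrow neck; compare Jauregui's work \cite{Jauregui} on lower semicontinuity in the time-symmetric case. We therefore proceed in three steps.

First, we let the graph run close to null hypersurfaces and exclude necks by the focusing argument behind Hawking's area theorem \cite{Hawking}, much as in Penrose's heuristic for his inequality \cite{Penrose}.

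Second, we replace the interior of $\Sigma_1$ by a dilute cloud of matter of almost the same mass. This gluing step is a simple relative of the constructions of Corvino and Huang \cite{CH}, Czimek and Rodnianski \cite{CR}, and Mao, Oh, and Tao \cite{MOT}. The use of Bogovskii operators comes from \cite{MOT}.

Third, we show that the total mass accounts for almost all of the rest mass of the matter outside a region of controlled boundary area. We combine the Jang equation \cite{SY} with the harmonic functions of Bray, Kazaras, Khuri, and Stern \cite{BKKS} and an argument of Dong and Song \cite{DS}. Allen, Bryden, Kazaras, and Khuri \cite{ABKK} used this combination to prove a Penrose inequality with a suboptimal constant. Here the suboptimal constant only enters an error term, which disappears as the cloud is diluted. We do not use the sharp spacetime Penrose inequality announced in \cite{OAI}.

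\subsection{Spacetimes with oscillating mass}
The DEC cannot be traded for the other standard energy conditions. We give an explicit globally hyperbolic spacetime satisfying the weak and strong energy conditions whose Cauchy surfaces have different masses. Its mass parameter oscillates like $\sin(\ln r)$ along outgoing light rays.

\medskip
\textbf{Structure of the paper.} Section \ref{notation} fixes the decay conditions. The three steps above are carried out in Sections \ref{slices}, \ref{gluing}, and \ref{redshift}, and combined in Section \ref{proof}. Section \ref{example} contains the example. Figure \ref{table} compares the results.

\section{Notation and decay conditions}\label{notation}

\begin{notation}
In a chart $x$ with $r=|x|$, we write $f=\Oo_k(r^a)$ if $|\partial^jf|\le C_jr^{a-j}$ for all $j\le k$. The Euclidean metric is $\delta$, and $B_s=\{|x|<s\}$. We regard $(\rho,J)$, expressed in an orthonormal frame, as a vector in Minkowski space. The DEC says that this vector is future causal or zero, and it is \emph{strict} if $\rho>|J|$. We call
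\[
\mu:=\sqrt{\rho^2-|J|^2}
\]
the \emph{rest mass density}. By the reverse triangle inequality, adding a future causal vector to $(\rho,J)$ does not decrease $\mu$.
\end{notation}

\begin{definition}[Asymptotically flat ends]
An end of a smooth initial data set $(M,g,K)$ is \emph{asymptotically flat} if it has a chart $x$ onto $\{|x|\ge r_0\}\subset\R^3$ in which
\[
g=\delta+\Oo_2(r^{-\tau}),\qquad K=\Oo_1(r^{-1-\tau}),\qquad \rho,J\in L^1
\]
for some $\tau>\frac12$. We may and do assume $\tau\le1$. Its \emph{ADM energy-momentum} $\p=(E,\vec P)$ is given by
\[
E=\lim_{r\to\infty}\frac1{16\pi}\int_{\partial B_r}(g_{ij,i}-g_{ii,j})\frac{x^j}r\,dA,\quad
P_i=\lim_{r\to\infty}\frac1{8\pi}\int_{\partial B_r}(K_{ij}-K_{ll}\delta_{ij})\frac{x^j}r\,dA.
\]
\end{definition}

The flow lines of a timelike vector field identify any two Cauchy surfaces, and hence their ends. This is the meaning of ``the same end'' in Theorem \ref{main}.

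We will need two standard formulas. The linearization of \eqref{constraints} at the Euclidean data is
\[
\Lc(h,K):=\Big(\tfrac1{16\pi}(h_{ij,ij}-h_{ii,jj}),\ \tfrac1{8\pi}(K_{ij,j}-K_{jj,i})\Big).
\]
If $g$ and $K$ obey the pointwise bounds above, then
\begin{equation}\label{linear}
(\rho,J)=\Lc(g-\delta,K)+\Oo(r^{-2-2\tau}).
\end{equation}
Next, for $u>0$ the densities $(\tilde\rho,\tilde J)$ of $(u^4g,u^2K)$ satisfy
\begin{equation}\label{conformal}
u^4(\tilde\rho,\tilde J)=(\rho,J)+\frac1{2\pi u}\big(-\Delta_gu,\ K(\nabla u,\cdot)\big)
\end{equation}
in corresponding orthonormal frames. This change therefore preserves the DEC wherever $-\Delta_gu\ge|K||\nabla u|$.

\section{Interpolating time-slices without necks}\label{slices}

In this section, we work in the setting of Theorem \ref{main}. By Bernal and S\'anchez \cite{BS}, we can write
\[
\mathfrak M=\R\times\Sigma_1,\qquad \mathfrak g=-N^2dt^2+g_t,\qquad \Sigma_1=\{t=0\}.
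\]
Then $\Sigma_2$ is the graph of a smooth function $T_2$. Let $x$ and $z$ be the asymptotic charts of $\Sigma_1$ and $\Sigma_2$. After enlarging $r_0$, we extend $g_0$ from $\{|x|\ge r_0\}$ to a metric on $\R^3$ with $\frac12\delta\le g_0\le2\delta$.

Let $T$ be a locally Lipschitz function on $\{|x|\ge r_0\}$ that vanishes near the boundary. Its graph carries the quadratic form
\[
\gamma_T:=g_{T(x)}-N^2(T(x),x)\,dT^2,
\]
which we extend to $\R^3$ by $g_0$.

\begin{proposition}\label{slice}
For every $s\ge r_0$, there is a smooth function $T_*$ with spacelike graph such that $T_*=0$ for $|x|\le3s$, $T_*=T_2$ near infinity, and
\begin{equation}\label{noneck}
\operatorname{vol}_\delta(D\cap B_{3s})\le C_0\,s\,\operatorname{area}_{\gamma_{T_*}}(\partial D)
\end{equation}
for all compact smooth domains $D\subset\R^3$. The constant $C_0$ is universal.
\end{proposition}

We first construct a piecewise null slice, so we need a notion of area for degenerate metrics. For a measurable, positive semidefinite $\gamma$ and $\eta\in C_c^\infty(\R^3)$, set
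\[
\Vc(\gamma,\eta):=\int_{\R^3}\sqrt{(\operatorname{cof}\gamma)(d\eta,d\eta)}\,dx .
\]
This is invariant under diffeomorphisms, and it equals $\int|\nabla\eta|\,dV$ if $\gamma$ is Riemannian. The integrand is $|d\eta|_\delta$ times the square root of the determinant of $\gamma$ on the plane $\ker d\eta$. It is therefore monotone, concave, and homogeneous of degree one in $\gamma$.

\begin{proof}
By approximation of characteristic functions, it suffices to find $T_*$ with
\begin{equation}\label{poincare}
\int_{B_{3s}}\eta\,dx\le C\,s\,\Vc(\gamma_{T_*},\eta)\qquad\text{for all }0\le\eta\in C_c^\infty(\R^3).
\end{equation}
All constants $C$ in this proof are universal. For the causality theory used below, see \cite[Chap.~10,~14]{ONeill}.

\emph{Step 1: a piecewise null slice.}
Set
\[
\Ec:=\{|z|\ge r_1\}\subset\Sigma_2,\qquad S:=\partial\Ec,\qquad Z:=J^+(\Ec)\cup J^-(\Ec).
\]
The causal future and past of a compact set meet the Cauchy surface $\Sigma_2$ in a compact set. Hence $J^\pm(\Ec)$ are closed, and we can choose $r_1$ so large that
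\begin{itemize}
\item $Z$ misses the shell $\{t=0,\ r_0\le|x|\le4s\}$, and $\Ec$ lies over $\{|x|>4s\}$;
\item on $\Ec$, the induced metric lies between $\frac12\delta$ and $2\delta$ in the chart $z$;
\item the mean curvature of $S$ in $\Sigma_2$ satisfies $H>|\tr_SK|$.
\end{itemize}
Define
\begin{gather*}
T^+(x):=\inf\{t:(t,x)\in J^+(\Ec)\},\qquad T^-(x):=\sup\{t:(t,x)\in J^-(\Ec)\},\\
T:=\max\{T^-,\min\{0,T^+\}\}.
\end{gather*}
Since $T^-\le T_2\le T^+$, the function $T$ lies between $0$ and $T_2$. It equals $T_2$ on the projection of $\Ec$, and it vanishes wherever $(0,x)\notin Z$. The set
\[
\{t>T\}=\big(I^+(\Sigma_1)\cup I^+(\Ec)\big)\setminus J^-(\Ec)
\]
is an open future set. So the graph of $T$ is achronal, $T$ is locally Lipschitz, and $\gamma_T\ge0$ almost everywhere.

For $y\in S$, let $\Gamma^\pm(y,\lambda)$ be the future and past directed null geodesics normal to $S$ that point away from $\Ec$, with affine parameters depending smoothly on $y$. Each of them, maximally extended, meets $\Sigma_1$ exactly once and transversally, at a parameter $\lambda^\pm(y)$ that is smooth in $y$. Let
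\[
G^\pm:=\{y\in S:\ \lambda^\pm(y)\ge0,\ \Gamma^\pm(y,\lambda^\pm(y))\notin I^\pm(\Ec)\}.
\]
For $y\in G^\pm$, the segment $0\le\lambda\le\lambda^\pm(y)$ avoids $I^\pm(\Ec)$. Along it we have $t=T^\pm$ and $\pm t\le0$, so it lies in the graph of $T$. As it is contained in $Z$, it stays over $\{|x|>4s\}$. It has no focal point before its end, and distinct segments of the same family do not meet at interior points.

Let $j^\pm(y,\lambda)$ be the area element of the null congruence relative to that of $S$. Its expansion is initially negative by the choice of $S$. The DEC implies the null energy condition, so the expansion remains negative by the Raychaudhuri equation. Thus $j^\pm$ decreases along each of these segments.

\emph{Step 2: the inequality for $T$.}
For $\omega\in\mathbb S^2$, let $q(\omega)=r(\omega)\,\omega$ be the first point at which the coordinate ray in $\Sigma_1$ with direction $\omega$ meets $Z$. It exists because $\Ec$ projects onto a neighborhood of infinity, and $r(\omega)>4s$. Integration along these rays gives
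\begin{equation}\label{rays}
\int_{B_{3s}}\eta\,dx\le s\int_{\{r<r(\omega)\}}|d\eta|_\delta\,dx+9s^3\int_{\mathbb S^2}\eta(q(\omega))\,d\omega .
\end{equation}
On $\{r<r(\omega)\}$ we have $\gamma_T=g_0$, so the first term is at most $Cs\,\Vc(\gamma_T,\eta)$.

The point $q(\omega)$ lies on the boundary of $Z$, and so in neither of the sets $I^\pm(\Ec)$. It is therefore of the form $\Gamma^\pm(y,\lambda^\pm(y))$ with $y\in G^\pm$. The smooth map $y\mapsto\Gamma^\pm(y,\lambda^\pm(y))$ into $\Sigma_1$ has Jacobian $j^\pm(y,\lambda^\pm(y))$, since the area element of a null congruence does not depend on the cross-section. The projection $x\mapsto x/|x|$ has Jacobian at most $Cs^{-2}$ on $\{|x|\ge4s\}$.

Regard $\eta$ as a function of $(y,\lambda)$. The area formula and the monotonicity of $j^\pm$ yield
\begin{align*}
s^2\int_{\mathbb S^2}\eta(q(\omega))\,d\omega
&\le C\sum_\pm\int_{G^\pm}(\eta\,j^\pm)(y,\lambda^\pm(y))\,dA(y)\\
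&\le C\int_S\eta\,dA+C\sum_\pm\int_{G^\pm}\int_0^{\lambda^\pm(y)}|\partial_\lambda\eta|\,j^\pm\,d\lambda\,dA(y).
\end{align*}
Radial integration in the chart $z$ gives
\[
\int_S\eta\,dA\le C\int_\Ec|\nabla\eta|\,dV\le C\,\Vc(\gamma_T,\eta).
\]

It remains to bound the double integrals. The projection of $\Gamma^\pm$ to $\R^3$ is injective on $\{y\in G^\pm,\ 0<\lambda<\lambda^\pm(y)\}$, and its differential is invertible there. At almost every point of its image, $T$ is differentiable. The tangent space of the graph at such a point contains the null vector $\partial_\lambda\Gamma^\pm$ and no timelike vector. It is hence the orthogonal complement of $\partial_\lambda\Gamma^\pm$, which is the image of $d\Gamma^\pm$.

In the coordinates $(y,\lambda)$, the form $\gamma_T$ thus has kernel $\partial_\lambda$ and transversal area element $j^\pm dA$. The integrand of $\Vc$ becomes $|\partial_\lambda\eta|\,j^\pm\,d\lambda\,dA$, so each double integral is at most $\Vc(\gamma_T,\eta)$. Together with \eqref{rays}, this proves \eqref{poincare} with $T$ in place of $T_*$.

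\emph{Step 3: making the slice spacelike.}
Outside a compact subset of $\{|x|\ge4s\}$, the function $T$ is smooth and has spacelike graph. Choose $\chi\in C_c^\infty(\{|x|>3s\},[0,1])$ equal to $1$ near that subset. Choose $\Lambda>0$ such that
\[
-\tfrac\Lambda4 g_t\le\partial_tg_t\le\tfrac\Lambda4g_t,\qquad |\partial_t\ln N^2|\le\tfrac\Lambda4
\]
on a compact neighborhood of the graph over $\operatorname{supp}\chi$. For small $\ve>0$, put
\[
T':=T-\ve\chi\sinh(\Lambda T),\qquad a:=\ve\Lambda\cosh(\Lambda T).
\]
We take $\ve$ so small that $a\le\frac12$ on $\operatorname{supp}\chi$. In the interior of $\{\chi=1\}$, we have $|T'-T|\le a/\Lambda$ and $dT'=(1-a)\,dT$. Hence
\[
\gamma_{T'}\ge(1-\tfrac a2)\,g_T-(1+\tfrac a2)(1-a)^2N^2dT^2\ge(1-a)\,\gamma_T+\tfrac a2\,g_T .
\]
On the rest of $\operatorname{supp}\chi$, the function $T'$ is $C^1$-close to a function with spacelike graph. For small $\ve$, it follows that $\gamma_{T'}\ge\frac12\gamma_T$ almost everywhere, and that $\gamma_{T'}$ is uniformly positive definite on $\operatorname{supp}\chi$.

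\emph{Step 4: smoothing.}
Let $\varphi\ge0$ be a mollifier with small support. For $w$ in this support, $\Phi_w(x):=x+\chi(x)w$ is a diffeomorphism that is the identity outside $\operatorname{supp}\chi$. Set
\[
T_*:=\int T'\circ\Phi_w\ \varphi(w)\,dw .
\]
This function is smooth where $\chi>0$ because it is a mollification there. It is smooth near $\{\chi=0\}$ because $T'$ is. It vanishes for $|x|\le3s$ and equals $T_2$ near infinity.

By Jensen's inequality, $dT_*^2\le\int d(T'\circ\Phi_w)^2\,\varphi(w)\,dw$. The coefficients of $\mathfrak g$ are continuous and $T'$ is Lipschitz on $\operatorname{supp}\chi$. On that set we therefore have
\[
\gamma_{T_*}\ge\int\Phi_w^*\gamma_{T'}\,\varphi(w)\,dw-o(1)\,\delta
\]
as the support of $\varphi$ shrinks. Uniform positivity absorbs the error, so
\[
\gamma_{T_*}\ge\frac12\int\Phi_w^*\gamma_{T'}\,\varphi(w)\,dw
\]
on all of $\R^3$. In particular, the graph of $T_*$ is spacelike. The properties of $\Vc$ give
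\[
\Vc(\gamma_{T_*},\eta)\ge\frac14\int\Vc(\gamma_T,\eta\circ\Phi_w^{-1})\,\varphi(w)\,dw .
\]
Since $\Phi_w$ is the identity on $B_{3s}$, Step 2 now implies \eqref{poincare}.
\end{proof}

\section{Converting ADM-mass into matter}\label{gluing}

We now show that a timelike difference of ADM energy-momenta can be realized by matter in a large annulus. Let $A:=\{1<|x|<2\}$ and
\[
v:=-\exp\Big(\frac{-1}{(|x|-1)(2-|x|)}\Big)\quad\text{on }A,\qquad v:=0\quad\text{elsewhere}.
\]
There is a concentric open annulus $A'\Subset A$ such that
\begin{equation}\label{edge}
0<|v|+|\partial v|+|\partial^2v|\le -C\Delta v\qquad\text{on }A\setminus A'.
\end{equation}
Fix another such annulus with $A'\Subset A''\Subset A$. Fix also a radial function $0\le b\in C_c^\infty(A'')$ with $b>0$ on $\overline{A'}$ and $\int b\,dx=1$.

Let $\mathcal K$ be the ten-dimensional space of pairs consisting of an affine function and a Euclidean Killing field. Integration by parts shows that $\Lc$ maps compactly supported pairs into the $L^2$-orthogonal complement of $\mathcal K$. The converse is known, see for example \cite{MOT}. We include a proof of the version we need.

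\begin{lemma}\label{bog}
If $(f,F)\in C_c^\infty(A'')$ is $L^2$-orthogonal to $\mathcal K$, then $\Lc(h,k)=(f,F)$ for symmetric tensor fields $h,k\in C_c^\infty(A'')$ with
\[
\|h\|_{C^2}+\|k\|_{C^1}\le C\|(f,F)\|_{C^1}.
\]
\end{lemma}

\begin{proof}
Bogovskii's linear operator $\mathcal B$ maps functions in $C_c^\infty(A'')$ with integral zero to vector fields in $C_c^\infty(A'')$. It satisfies $\dv\mathcal Bf=f$ and is bounded from $W^{l,4}$ to $W^{l+1,4}$ for every $l\ge0$ \cite[Sec.~III.3]{Galdi}.

The components of $X:=\mathcal Bf$ have integrals $-\int x^if=0$. The symmetric part $\sigma$ of $(\mathcal BX_i)_j$ is thus defined and satisfies $\sigma_{ij,ij}=f$. Take $h:=16\pi(\sigma-\frac12\tr\sigma\,\delta)$.

Next, let $\alpha_{ij}:=(\mathcal BF_i)_j$. Then $\alpha_{ij}-\alpha_{ji}$ has integral $\int(x^iF_j-x^jF_i)=0$, so we may set $\beta_{ijl}:=(\mathcal B(\alpha_{ij}-\alpha_{ji}))_l$. The tensor
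\[
\pi_{ij}:=\alpha_{ij}-\tfrac12\,\partial_l(\beta_{ijl}-\beta_{ilj}-\beta_{jli})
\]
is symmetric. The bracket is antisymmetric in $j$ and $l$, so $\pi_{ij,j}=F_i$. Take $k:=8\pi(\pi_{ij}-\frac12\pi_{ll}\delta_{ij})$. The estimate follows from $W^{3,4}\subset C^2$ and $W^{2,4}\subset C^1$.
\end{proof}

\begin{proposition}\label{glue}
Let $(g^\pm,K^\pm)$ be asymptotically flat ends of order $\tau$ that satisfy the DEC and are given in the same coordinates. Assume that $\q:=\p^+-\p^-$ is future timelike, and let $0<\ve<1$. For all large $s$, there are smooth data $(g,K)$ satisfying the DEC that equal $(g^-,K^-)$ for $|x|\le s$ and $(g^+,K^+)$ for $|x|\ge2s$. In between, $|g-\delta|\le Cs^{-\tau}$ with $C$ independent of $s$, and
\begin{equation}\label{cloud}
\mu\ge(1-\ve)\,|\q|\,s^{-3}\,b(x/s).
\end{equation}
\end{proposition}

\begin{proof}
Extend $\mathbf d:=(g^+-g^-,K^+-K^-)$ smoothly to $\R^3$. By \eqref{linear}, $\Lc\mathbf d$ is integrable, and the divergence theorem gives $\int\Lc\mathbf d\,dx=\q$.

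Let $\chi$ be a radial cut-off function passing from $0$ to $1$ within a compact subset of $A''$, and set $\chi_s:=\chi(\cdot/s)$. The commutator
\[
\mathbf c:=\Lc(\chi_s\mathbf d)-\chi_s\Lc\mathbf d=(1-\chi_s)\Lc\mathbf d-\Lc((1-\chi_s)\mathbf d)
\]
is supported in $sA''$. It contains at most one derivative of $g^\pm$ and none of $K^\pm$. Therefore $|\mathbf c|+s|\partial\mathbf c|\le Cs^{-2-\tau}$.

For $\mathbf k\in\mathcal K$, the second expression for $\mathbf c$ and dominated convergence show that
\[
\int\mathbf c(x)\cdot\mathbf k(x/s)\,dx\ \longrightarrow\ \q\cdot\mathbf k(0)=\int b\,\q\cdot\mathbf k\,dx\qquad\text{as }s\to\infty,
\]
where the dot is the Euclidean product. The pairing $\int b\,\mathbf k\cdot\mathbf k'\,dx$ is positive definite on $\mathcal K$. Hence there are $\q_s\in\mathcal K$, converging to the constant $\q$, such that $s^{-3}(b\,\q_s)(x/s)-\mathbf c$ is orthogonal to $\mathcal K$.

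Rescaling Lemma \ref{bog}, we obtain $(h,k)$ supported in $sA''$ with
\[
\Lc(h,k)=s^{-3}(b\,\q_s)(x/s)-\mathbf c,\qquad h=\Oo_2(s^{-\tau}),\qquad k=\Oo_1(s^{-1-\tau}).
\]
Set $(\hat g,\hat K):=(g^-,K^-)+\chi_s\mathbf d+(h,k)$. By \eqref{linear} and $2+2\tau>3$, its densities on $sA$ are
\[
(1-\chi_s)(\rho^-,J^-)+\chi_s(\rho^+,J^+)+s^{-3}b(x/s)\,\q+o(s^{-3}).
\]
All terms are $\Oo(s^{-2-\tau})$, and all metrics involved are $\delta+\Oo(s^{-\tau})$. The choice of orthonormal frame thus only affects the error term.

We absorb this error by a conformal change. The vector
\[
\mathbf w:=\ve\,b\,\q+\frac\kappa{2\pi}\,(-\Delta v,\vec0\,)
\]
is future timelike on $\overline{A'}$ if $\kappa>0$ is small enough. By \eqref{edge}, it is then future timelike on the whole compact set $\overline{A''}$. Fix such a $\kappa$ and set
\[
u:=1+\kappa s^{-1}v(x/s),\qquad (g,K):=(u^4\hat g,u^2\hat K).
\]
On $sA''$, formula \eqref{conformal} shows that $(\rho,J)$ is the sum of a future causal or zero vector and
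\[
(1-\ve)\,s^{-3}b(x/s)\,\q+s^{-3}\big(\mathbf w(x/s)+o(1)\big).
\]
For large $s$, this gives the DEC and \eqref{cloud} there.

On $s(A\setminus A'')$, the pair $(\hat g,\hat K)$ is one of the given data sets. There \eqref{edge} implies
\[
-\Delta_{\hat g}u-|\hat K||\nabla u|\ge\kappa s^{-3}(1-Cs^{-\tau})\,(-\Delta v)(x/s)\ge0 ,
\]
so the DEC is preserved.
\end{proof}

\section{The redshift of dilute matter}\label{redshift}

Matter deep in a potential well contributes less than its rest mass to the total mass. We will show that the region where this loss is significant can be enclosed by a surface whose area is controlled by the total mass. All constants $C,c$ in this section are universal unless stated otherwise.

We start with a Riemannian statement. Its proof adapts the argument of Dong and Song \cite{DS}.

\begin{lemma}\label{enclose}
Let $Y\subset\R^3$ be connected and the complement of a bounded, possibly empty, smooth open set. Let $g$ be a metric on $Y$ with $R\ge0$ that is asymptotically flat in some chart, with mass $m$. Assume that $\partial Y$ has positive mean curvature with respect to the normal pointing out of $Y$.

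Then $m\ge0$. Moreover, for each $\eta\in C_c^\infty(Y,[0,1])$ there is a compact smooth domain $D\subset\R^3$ whose interior contains $\overline{\R^3\setminus Y}$ and $\{\eta=1\}$, such that
\[
\operatorname{area}(\partial D)\le C\Big(m+\int_Y|\nabla\eta|^2\,dV\Big)^2 .
\]
\end{lemma}

\begin{proof}
Extend $g$ to $\R^3$. If $\partial Y\ne\emptyset$, then $\partial Y$ and large coordinate spheres are barriers, and area minimization gives a minimal surface enclosing $\R^3\setminus Y$. The exterior region $Y_{\rm ext}$ of \cite[Lemma~4.1]{HI} therefore lies in $Y$.

Let $U=(u^1,u^2,u^3)$ consist of the harmonic functions on $Y_{\rm ext}$ that satisfy Neumann boundary conditions and are asymptotic to the coordinate functions. By \cite[Thm~1.2]{BKKS},
\begin{equation}\label{bkks}
16\pi m\ge\int_{Y_{\rm ext}}\Big(\frac{|\nabla^2u^i|^2}{|\nabla u^i|}+R\,|\nabla u^i|\Big)\,dV\qquad(i=1,2,3).
\end{equation}
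In particular, $m\ge0$.

Let $Q$ be the Euclidean norm of the matrix $\langle\nabla u^i,\nabla u^j\rangle-\delta^{ij}$. Then $Q\to0$ at infinity, and $Q\ge1$ on $\partial Y_{\rm ext}$ by the boundary condition. Let $\Omega$ be the unbounded component of $\{Q<\frac12\}$. On $\Omega$, the squared singular values of $dU$ lie in $[\frac12,\frac32]$, and we orient $\R^3$ so that $\det dU>0$ there. From \eqref{bkks} we get $\int_\Omega|\nabla Q|^2\le Cm$.

Fix a smooth $\chi:\R\to[0,1]$ that vanishes below $\frac14$ and equals $1$ above $\frac13$. Set
\[
\varphi:=1-(1-\eta)(1-\chi(Q))\quad\text{on }\Omega,\qquad \varphi:=1\quad\text{on }\R^3\setminus\Omega .
\]
This function is smooth and compactly supported, and
\[
\Lambda:=\int|\nabla\varphi|^2\le C\Big(m+\int|\nabla\eta|^2\Big).
\]
It suffices to find a regular value $t\in(0,1)$ for which $D_t:=\{\varphi\ge t\}$ has boundary area $a(t)\le C\Lambda^2$. Let $a_0$ be the infimum of $a$ over these regular values. We may assume $a_0>0$.

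Extend $U$ smoothly to $\R^3$ and set
\[
V(t):=\int_{D_t}U^*(dy^1\wedge dy^2\wedge dy^3),\qquad e(t):=\int_{\partial D_t}|\nabla\varphi|\,dA.
\]
Then $V(t)=\int n_t\,dy$, where $n_t$ is the degree of $U|_{D_t}$. Since $\partial D_t\subset\Omega$, Stokes' theorem bounds the total variation of $n_t$ by $\frac32a(t)$. As $n_t$ is integer valued, the Sobolev inequality gives
\[
|V(t)|\le\int|n_t|^{3/2}\,dy\le C\,a(t)^{3/2}.
\]
The function $V$ is nonincreasing on $(0,1)$. By the coarea formula and the Cauchy--Schwarz inequality, for almost every $t$,
\[
-V'(t)\ge c\int_{\partial D_t}\frac{dA}{|\nabla\varphi|}\ge c\,\frac{a(t)^2}{e(t)}\ge c\,\frac{a_0^2+|V(t)|^{4/3}}{e(t)} .
\]
Using $\int_0^1e\,dt=\Lambda$, we conclude that
\[
\frac1\Lambda\le\int_0^1\frac{dt}{e(t)}\le C\int_{-\infty}^\infty\frac{dV}{a_0^2+|V|^{4/3}}=\frac{C}{\sqrt{a_0}} .
\]
Hence $a_0\le C\Lambda^2$.
\end{proof}

\begin{proposition}\label{dilute}
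Let $(g,K)$ be initial data on $\R^3$ satisfying the strict DEC. Assume that $K$ has compact support and that $g=(1+\frac m{2r})^4\delta+\Oo_\infty(r^{-2})$ in some chart near infinity. Then, for every $\ve\in(0,\frac12)$, there is a compact smooth domain $D$ with
\[
\operatorname{area}(\partial D)\le\frac{C\,m^2}{\ve^4}\qquad\text{and}\qquad m\ge(1-\ve)^2\int_{\R^3\setminus D}\mu\,dV .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the Jang metric.}
We use the following results of Schoen and Yau \cite[Prop.~4, Cor.~2, (2.25)]{SY}, see also \cite[Sec.~2]{Eichmair}. There is a connected open set $\bar M\subset\R^3$ with bounded complement and smooth, possibly empty, boundary. On $\bar M$ there is a solution $f$ of Jang's equation with these properties.
\begin{itemize}
\item We have $f=\Oo_\infty(r^{-1/2})$ at infinity, and $\bar g:=g+df^2$ is complete. Its asymptotically flat end has mass $m$ and scalar curvature $\bar R=\Oo(r^{-4})$.
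\item Each of the other ends converges in $C^{2,\alpha}$ to a cylinder $S\times[0,\infty)$ with metric $g|_S+dt^2$, where $S$ is a component of $\partial\bar M$.
\item There is a vector field $X$, with $X=o(r^{-2})$ at infinity, such that
\[
\bar R\ge16\pi\sigma+2|X|_{\bar g}^2-2\dv_{\bar g}X,\qquad \sigma:=\rho-\frac{J(\nabla f)}{\sqrt{1+|\nabla f|_g^2}} .
\]
\end{itemize}
By the strict DEC, $\sigma$ has a positive lower bound on the cylindrical ends. The reverse Cauchy--Schwarz inequality in Minkowski space gives
\begin{equation}\label{rest}
\sigma\,d\bar V=\Big(\rho\sqrt{1+|\nabla f|_g^2}-J(\nabla f)\Big)\,dV\ge\mu\,dV .
\end{equation}
This holds whatever the slope of $f$ is, which is why we will need no bound on relative boosts.

From now on, gradients refer to $\bar g$. Integration by parts yields
\begin{equation}\label{form}
\mathcal Q(\phi):=\int_{\bar M}\big(8|\nabla\phi|^2+\bar R\phi^2\big)\,d\bar V\ge\int_{\bar M}\big(6|\nabla\phi|^2+16\pi\sigma\phi^2\big)\,d\bar V
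\end{equation}
for compactly supported $\phi$. Let $\mathcal H$ be the completion of $C_c^\infty(\bar M)$ in the norm whose square is $\int_{\bar M}|\nabla\phi|^2$ plus the integral of $\phi^2$ over the cylindrical ends. By Hardy's inequality and \eqref{form}, $\mathcal Q$ is bounded and coercive on $\mathcal H$. Inequality \eqref{form} extends to $\chi_\infty+\mathcal H$, where $\chi_\infty$ is a cut-off function supported in the asymptotically flat end and equal to $1$ near its infinity.

Let $u$ minimize $\mathcal Q$ on $\chi_\infty+\mathcal H$. Then $Lu=0$ for $L:=-8\Delta_{\bar g}+\bar R$. Since $|u|$ is also a minimizer, $u>0$. Standard elliptic estimates show that $u\to0$ in $C^1$ along the cylindrical ends, and that $u=1+\frac ar+\Oo_2(r^{-3/2})$ at infinity for a constant $a$. The scalar flat metric $u^4\bar g$ has mass $\tilde m=m+2a$. Integrating $uLu=0$ by parts gives
\begin{equation}\label{drop}
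16\pi(m-\tilde m)=\mathcal Q(u).
\end{equation}

\emph{Step 2: opening the cylindrical ends.}
Apply \eqref{form} to products of a function on $S$ with long cut-off functions of $t$, supported far out on an end. This shows that the first eigenvalue $\lambda$ of $-8\Delta_S+R_S$ is positive. Let $\phi_S>0$ be a first eigenfunction, and choose $\beta>0$ with $8\beta^2<\lambda$.

Let $w\ge0$ be smooth, supported on the cylindrical ends, and equal to $\phi_Se^{\beta t}$ far out on each of them. There $Lw=(\lambda-8\beta^2+o(1))\,w>0$. Hence $Lw\ge-\psi$ for some $0\le\psi\in C_c^\infty(\bar M)$. The solution $w'\in\mathcal H$ of $Lw'=\psi$ is nonnegative and tends to $0$ in $C^1$ along the cylindrical ends. For $\theta>0$, set
\[
u_\theta:=u+\theta(w+w'),\qquad g_\theta:=u_\theta^4\,\bar g .
\]
Then $Lu_\theta\ge0$, so $g_\theta$ has nonnegative scalar curvature. Its mass $m_\theta$ tends to $\tilde m$ as $\theta\to0$.

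The cross-section $\{t=t_0\}$ has $g_\theta$-mean curvature $u_\theta^{-2}(\bar H+4\,\partial_\nu\ln u_\theta)$. For fixed $\theta$, the bracket tends to $4\beta>0$ as $t_0\to\infty$. Lemma \ref{enclose} therefore applies to $g_\theta$ on $Y:=\bar M\setminus\{t>t_0\}$ for large $t_0$. If there are no cylindrical ends, we take $w=w'=0$ and $Y=\R^3$.

It follows that $m_\theta\ge0$, and hence $\tilde m\ge0$. Combining \eqref{rest}, \eqref{form}, and \eqref{drop}, we find
\begin{equation}\label{weighted}
m\ge\int_{\bar M}\mu\,u^2\,dV>0,\qquad \int_{\bar M}|\nabla u|^2\,d\bar V\le3\pi m,\qquad \tilde m\le m .
\end{equation}

\emph{Step 3: enclosing the redshifted region.}
Let $\eta\in[0,1]$ be a smooth function of $u$ that equals $1$ where $u\le1-\ve$, vanishes where $u\ge1-\frac\ve2$, and satisfies $|\nabla\eta|\le4\ve^{-1}|\nabla u|$. The support of $\nabla\eta$ is compact in $\bar M$. Choose $\theta$ so small that $m_\theta\le2m$ and $u_\theta\le2$ on this support. Then choose $t_0$ as above, with $u<1-\ve$ on $\{t\ge t_0\}$.

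By \eqref{weighted}, the Dirichlet energy of $\eta$ with respect to $g_\theta$ is
\[
\int u_\theta^2\,|\nabla\eta|^2\,d\bar V\le Cm\,\ve^{-2}.
\]
Lemma \ref{enclose} gives a domain $D$ whose boundary has $g_\theta$-area at most $Cm^2\ve^{-4}$. The closure of $\R^3\setminus D$ lies in $\bar M$, and $u>1-\ve$ on it. In particular, $g_\theta\ge\frac1{16}g$ along $\partial D$, which proves the area bound. The mass bound follows from the first inequality in \eqref{weighted}.
\end{proof}

\section{Invariance of the mass}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\p'$ be any future timelike vector such that $\p'-\p_2$ is future timelike. We will show that
\begin{equation}\label{claim}
m:=|\p'|\ge|\p_1| .
\end{equation}
Fix $\ve\in(0,\frac12)$ and let $s$ be large. The graph of the function $T_*$ from Proposition \ref{slice} satisfies the DEC because it is a time-slice of $\mathfrak M$. We modify its data in three places.

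\emph{Step 1: the interior.}
Apply Proposition \ref{glue} at the scale $s$, with the Euclidean data inside and the data of $\Sigma_1$ outside. Here $\q=\p_1$. As $T_*=0$ for $|x|\le3s$, we can insert the result into our graph. This gives data on all of $\R^3$ satisfying the DEC. On $B_{2s}$, we have $g=\delta+\Oo(s^{-\tau})$ and
\begin{equation}\label{inner}
\mu\ge(1-\ve)\,|\p_1|\,s^{-3}\,b(x/s).
\end{equation}

\emph{Step 2: the exterior.}
Consider the Schwarzschild spacetime of mass $m$ in isotropic coordinates $(y^0,y)$. A Lorentz transformation gives coordinates $(z^0,z)$ in which the slice $\{z^0=0\}$ has energy-momentum $\p'$, see \cite{Chr86}. The static slice $\{y^0=0\}$ becomes $\{z^0=\vec v\cdot z\}$ with $|\vec v|<1$.

Choose $s'$ so large that the graph of $T_*$ contains $\{|z|\ge s'\}\subset\Sigma_2$. Increasing $s'$ if necessary, apply Proposition \ref{glue} at the scale $s'$, with $\Sigma_2$ inside and $\{z^0=0\}$ outside.

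We next bring the end to rest by a graph that varies slowly in $\ln|z|$. Fix a smooth $\zeta:\R\to[0,1]$ that vanishes on $(-\infty,1]$, equals $1$ for large arguments, and satisfies $\vartheta:=|\vec v|\,(1+\sup|\zeta'|)<1$. For $|z|\ge2s'$, replace $\{z^0=0\}$ by
\[
z^0=\zeta\big(\ln(|z|/s')\big)\ \vec v\cdot z .
\]
The slope of this graph is at most $\vartheta$. Along it, $|y|^2\ge(1-|\vec v|^2)|z|^2$, so the Schwarzschild metric differs from the Minkowski metric by $\Oo(|z|^{-1})$. For large $s'$, the graph is thus a vacuum time-slice whose metric is at least $\frac12(1-\vartheta^2)\delta$.

The resulting data $(g,K)$ on $\R^3$ satisfy the DEC and \eqref{inner}. Near infinity, $K=0$ and $g=(1+\frac m{2|y|})^4\delta$ in the chart $y$. Moreover,
\begin{equation}\label{compare}
g\ge c_1\,\gamma_{T_*}\qquad\text{on }\R^3,
\end{equation}
where $c_1>0$ depends only on $\p'$.

\emph{Step 3: making the DEC strict.}
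By Alexander's theorem, the region between a small $x$-sphere and a large $y$-sphere is a product. So there is a function $r$ that equals $|x|$ near the origin and $|y|$ near infinity, and that is smooth without critical points away from the origin.

For $w:=\int_r^\infty e^{\Lambda(r')}dr'$, the inequality $-\Delta_gw>|K||\nabla w|$ reads
\[
\Lambda'(r)\,|\nabla r|^2+\Delta_gr>|K||\nabla r| .
\]
It holds near the origin for $\Lambda=\ln r$. It holds near infinity if $w$ is a positive multiple of $(r^{-1}-r^{-2})(1+\frac m{2r})^{-1}$. On any compact interval in between, it holds once $\Lambda'$ is large. Patching these choices of $\Lambda'$ by a partition of unity gives a smooth $w>0$ satisfying the inequality everywhere.

Apply the conformal change \eqref{conformal} with $u=1+\theta w$ and small $\theta>0$. The new data satisfy the assumptions of Proposition \ref{dilute}, with mass at most $m+\ve$. Neither the metric nor the measure $\mu\,dV$ has decreased.

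\emph{Step 4: conclusion.}
Let $D$ be the domain given by Proposition \ref{dilute}. By \eqref{noneck} and \eqref{compare}, we have $\operatorname{vol}_\delta(D\cap B_{2s})\le C_1s$, where $C_1$ depends only on $\p'$ and $\ve$. Together with \eqref{inner}, this yields
\[
m+\ve\ge(1-\ve)^3\,|\p_1|\,\big(1-Cs^{-\tau}\big)\big(1-C_1s^{-2}\sup b\big),
\]
with $C$ independent of $s$. Letting $s\to\infty$ and then $\ve\to0$ proves \eqref{claim}.

Finally, take $\p'=\p_2+(\lambda,\vec0\,)$ and let $\lambda$ decrease to $\max\{0,|\vec P_2|-E_2\}$. If $\p_2$ were not future timelike, then $|\p'|\to0$, contradicting \eqref{claim}. So $\p_2$ is future timelike and $|\p_2|\ge|\p_1|$. Exchanging $\Sigma_1$ and $\Sigma_2$ gives equality.
\end{proof}

\section{An example with oscillating mass}\label{example}

Section \ref{slices} only used the null energy condition. The DEC was needed afterwards, on the interpolating slice. We now show that it is essential. On $\R\times\R^3$, let
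\begin{equation}\label{exmetric}
\begin{gathered}
\mathfrak g:=-N^2dt^2+u^4\delta,\qquad N:=\sqrt{1+r^2},\\
u:=1+\frac{m(t)}2\Big(\frac1N-\frac1{4N^2}\Big),\qquad m(t):=m_0\,(2+\sin t),
\end{gathered}
\end{equation}
where $m_0>0$ is small. Causal curves satisfy $|dx/dt|\le1+r$, so every slice $\{t=\text{const}\}$ is a Cauchy surface. Along outgoing radial light rays, $t=\ln r+\text{const}+o(1)$.

These slices have metric $g=u^4\delta$ and $K=\kappa g$ with $\kappa=2\,\partial_tu/(Nu)$. The components of $\mathfrak T$ are
\begin{gather*}
8\pi\rho=\tfrac12R+3\kappa^2,\qquad 8\pi J=-2\,d\kappa,\\
8\pi\Pi=\frac{\Delta_gN\,g-\nabla^2N}N+\operatorname{Ric}-\tfrac12Rg-\Big(\frac{2\,\partial_t\kappa}N+3\kappa^2\Big)g,
\end{gather*}
where $\Pi$ is the spatial stress.

The Euclidean Hessian of $N$ has eigenvalues $N^{-3},N^{-1},N^{-1}$. For $m_0=0$, we thus have $8\pi\Pi\ge N^{-2}\delta$, and the corrections are bounded by $Cm_0N^{-3}$. Furthermore,
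\[
\Delta_\delta\Big(\frac1N-\frac1{4N^2}\Big)=-\frac3{N^5}\Big(1-\frac1{2N}\Big)-\frac{r^2}{2N^6}\le-\frac1{2N^4}.
\]
For small $m_0$, it follows that
\[
\frac{m_0}{2N^4}\le8\pi\rho\le\frac{Cm_0}{N^4},\qquad |J|\le\frac{Cm_0}{N^3},\qquad 8\pi\Pi\ge\frac g{2N^2}.
\]
So $|J|^2$ is at most $\rho$ times the least eigenvalue of $\Pi$. Hence $\mathfrak T$ is positive semidefinite, which gives the weak energy condition. Since also $\tr_{\mathfrak g}\mathfrak T=\tr\Pi-\rho>0$, we get $\mathfrak{Ric}(X,X)\ge0$ for causal $X$, which is the strong energy condition. The DEC fails because the pressures exceed the energy density.

At $t=\pm\frac\pi2$, we have $K=0$ and $g=(1+\frac{m(t)}{2r})^4\delta+\Oo_\infty(r^{-2})$. This is the critical order of decay studied in \cite{CN}. We record the outcome.

\begin{example}[Slice-dependent mass]\label{ex}
For small $m_0>0$, the spacetime \eqref{exmetric} is globally hyperbolic and satisfies the weak and strong energy conditions. The slices $\{t=-\frac\pi2\}$ and $\{t=\frac\pi2\}$ are complete, totally geodesic, asymptotically flat Cauchy surfaces of positive scalar curvature. Their ADM-masses are $m_0$ and $3m_0$.
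\end{example}

\begin{figure}[ht]
\small
\begin{tabular}{p{3.7cm}|p{3.7cm}|p{3.7cm}}
spacetime & asymptotically flat slices & outcome\\\hline\hline
Schwarzschild & bounded graphs over $\{t=0\}$ & equal masses, center of mass may diverge \cite{CN}\\\hline
asymptotically empty, with boost-type domains or a no-radiation metric & in the same asymptotically flat end of spacetime & equal masses \cite{Chr88}\\\hline
globally hyperbolic, DEC & arbitrary Cauchy surfaces & equal masses, Thm~\ref{main}\\\hline
globally hyperbolic, weak and strong energy conditions & totally geodesic Cauchy surfaces & masses may differ, Ex.~\ref{ex}
\end{tabular}
\caption{Dependence of the ADM-mass on the time-slice under different assumptions on the spacetime.}\label{table}
\end{figure}

\end{document}
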